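\documentclass[10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\title{Branch-and-cut and the factor two for vertex cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that branch-and-cut needs $n^{\Omega(\log n/\log\log n)}$ nodes to improve, by any constant, on the integrality gap $2$ for vertex cover or on the gap $1/2$ for maximum cut. The tree may branch on arbitrary split disjunctions. It may use Chv\'atal-Gomory cuts, split cuts, and the $k$-halfspace and $k$-dimensional projection cuts of Basu and Jiang for $k\le\log n$. Coefficients and depth are unrestricted. The underlying theorem holds for every graph of bounded degree and logarithmic girth. In particular, branch-and-cut trees of polynomial size cannot match the eigenvalue bounds for stable sets and cuts in Ramanujan graphs. The proof is geometric and uses neither interpolation nor communication complexity.
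\end{abstract}

\section{Cutting planes and integrality gaps}

Cutting and branching are meant to move the value of a linear relaxation towards the integer optimum. A basic question is how much of the gap a limited amount of this work can close. The standard test case is the stable set problem in a graph $G=([n],E)$. Its edge relaxation
$$\{x\in[0,1]^n: x_u+x_v\le 1\mbox{ for all }uv\in E\}$$
contains the point $(\frac12,\dots,\frac12)$, even if $G$ has no stable set of size $\eps n$. After passing to complements, this is the integrality gap $2$ for vertex cover.

Basu and Jiang~\cite{BJ} proposed to go beyond Chv\'atal-Gomory (CG) cuts by using integer hulls of relaxations with $k$ halfspaces, or lattice hulls of $k$-dimensional projections. They measured strength by rank, and showed that for $k=2$ the rank is within a factor two of the split rank. But a round of a closure adds all cuts at no cost, and $n$ rounds of split cuts suffice for any polytope in $[0,1]^n$. Rank therefore cannot detect a need for superpolynomially many cuts. In this paper we count the cuts and branchings themselves.

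\paragraph{Branch-and-cut trees.} One definition covers all the cuts just mentioned.

\begin{definition}
A {\it $k$-dimensional cut} for a rational polytope $P\subseteq\R^n$ is a rational inequality that is valid for $\{x\in P: Bx\in\Z^k\}$, for some $B\in\Z^{k\times n}$. A {\it branch-and-cut tree} is a rooted tree with a rational polytope at each node. A non-leaf node with polytope $P$ has either one child, obtained by adding a $k$-dimensional cut to $P$, or two children
$$P\cap\{x:\langle a,x\rangle\le b\}\quad\mbox{and}\quad P\cap\{x:\langle a,x\rangle\ge b+1\},\qquad a\in\Z^n,\ b\in\Z.$$
The tree {\it proves} an inequality if the inequality is valid for the polytope of every leaf.
\end{definition}

CG cuts and split cuts are $1$-dimensional. The cuts that define the closures $\mathcal H_k$ and $\mathcal P_k$ of~\cite{BJ} are $k$-dimensional: take the rows of $B$ to be a basis of the integer points in the subspace onto which one projects. A pure cutting plane proof is a tree without branching, and in it every cut can be reused freely. Three questions arise.

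\begin{enumerate}
\item Can a tree of polynomial size always certify a ratio $2-\eps$ for vertex cover?
\item If not, does it help to use cuts of higher dimension?
\item Can a tree of polynomial size match the bounds given by the least eigenvalue of $G$?
\end{enumerate}

We answer all three negatively, the second for dimensions up to $\log n$. The result persists when all valid inequalities of small support are given for free. For $\delta>0$, let $Q_\delta(G)$ be the set of $x\in\R^n$ whose restriction to every set $U$ of at most $n^\delta$ vertices lies in the stable set polytope of $G[U]$.

\begin{theorem}\label{thm:main}
For all $d\ge3$, $\gamma>0$ and $0<\eps\le\frac1{10}$, there are $\delta,c>0$ such that the following holds for large $n$. Let $G$ be a graph on $n$ vertices with maximum degree at most $d$ and girth at least $\gamma\log n$. Consider a branch-and-cut tree whose root polytope contains $Q_\delta(G)$, whose cuts have dimension at most $\log n$, and which has at most $n^{c\log n/\log\log n}$ nodes. Then the polytope of some leaf contains a point with all but at most $n^{\delta/2}$ coordinates within $\eps/2$ of $\frac12-\eps$.
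\end{theorem}

For maximum cut we use integer variables $x_v$ for the vertices and $z_e$ for the edges. Let $M_\delta(G)$ be the set of $(x,z)$ with two properties. First, for every $U$ with $|U|\le n^\delta$, the coordinates indexed by the vertices and edges of $G[U]$ form a convex combination of vectors with $x\in\{0,1\}^U$ and $z_{uv}=|x_u-x_v|$. Second, $z$ satisfies the cycle inequalities
$$\sum_{e\in D}(1-z_e)+\sum_{e\in C\setminus D}z_e\ge1\qquad(C\mbox{ a cycle},\ D\subseteq C,\ |D|\mbox{ odd}).$$

\begin{corollary}\label{cor:gaps}
For every $0<\eps\le 1$ there are $\delta,c>0$ and infinitely many graphs $G$ of bounded degree for which the following statements hold. Both refer to trees with at most $n^{c\log n/\log\log n}$ nodes and cuts of dimension at most $\log n$.
\begin{enumerate}
\item Every stable set has at most $\eps n$ vertices, but no tree whose root polytope contains $Q_\delta(G)$ proves $\sum_vx_v\le(\frac12-\eps)n$. Equivalently, every vertex cover has at least $(1-\eps)n$ vertices, but no tree proves the lower bound $(\frac12+\eps)n$.
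\item Every cut has at most $(\frac12+\eps)|E|$ edges, but no tree whose root polytope contains $M_\delta(G)$ proves $\sum_ez_e\le(1-\eps)|E|$.
\end{enumerate}
In both cases the true bound follows from the least eigenvalue of $G$.
\end{corollary}

The ratios $2$ and $1/2$ are best possible, since the basic relaxations attain them. Section~\ref{sec:random} shows that random regular graphs are hard as well. The size bound is superpolynomial but not exponential; see Section~\ref{sec:future}.

\paragraph{A comparison with earlier size bounds.} Lower bounds of the form $2^{n^{\Omega(1)}}$ for compact integer programs were proved by Pudl\'ak~\cite{Pud} for CG cuts, by Dash~\cite{Dash} for split cuts, and by Gl\"aser and Pfetsch~\cite{GP} for general branching, which is also studied under the name Stabbing Planes~\cite{SP,FGI}. These proofs use monotone interpolation. Other bounds~\cite{DT,DDM} rely on exponentially many constraints or on continuous variables. The cited results concern infeasibility or exact optimality. To our knowledge, no superpolynomial bound at the ratios $2-\eps$ and $\frac12+\eps$ was known, even for pure CG proofs.

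\paragraph{A comparison with hierarchies and extended formulations.} Both gaps survive polynomially many rounds of the Lov\'asz-Schrijver~\cite{STT} and Sherali-Adams~\cite{CMM} hierarchies. Singh and Talwar~\cite{ST} proved the same for the CG closure, and theirs is the closest earlier result. The gaps also survive in all small extended formulations~\cite{CLRS,KMR,BFPS}. This says nothing about trees, because a formulation must serve all objectives while a tree is built for one. A recent preprint~\cite{OAI} shows that the ratio $2-\eps$ for vertex cover is NP-hard. Our bound needs no complexity assumption, and it holds on instances that an eigenvalue computation approximates well.

\paragraph{The method.} An adversary holds a fractional point in an affine space that contains integer points. It also keeps a list of {\it walls}, which are halfspaces that the point must stay well inside. Faced with a list of disjunctions, it can do one of two things. Either it commits to the first side of one of them, which is possible $n^{\Omega(1)}$ times. Or it commits to the second sides of all of them at once, which is possible $\Omega(\log n/\log\log n)$ times. The size bound is essentially the binomial coefficient of these two numbers.

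Several tools are borrowed. Rounding on locally tree-like graphs goes back to~\cite{STT,CMM}; our version combines ball carving~\cite{LS}, layering~\cite{Baker} and correlated sampling~\cite{KT}. Controlling an exponential potential by avoiding the top eigenvectors comes from discrepancy theory~\cite{LRR}. Solving linear equations by a local limit theorem follows Kuperberg, Lovett and Peled~\cite{KLP}.

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:gaps}}

We first fix notation. Let $d,\gamma,\eps$ and $G$ be as in Theorem~\ref{thm:main}, and put
$$p=\tfrac12-\eps,\qquad \eta=\frac{\eps}{20d}.$$
Constants depend only on $d,\gamma,\eps$, the number $n$ is large, and logarithms are natural. The norm $\|\cdot\|$ is Euclidean, and $\Pi_V$ is the orthogonal projection onto a subspace $V$. We identify $\R^F$ with the vectors of $\R^n$ that vanish outside $F$, and write $x|_F$ for $\Pi_{\R^F}x$.

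\begin{definition}
For $x\in[0,1]^n$, let $F(x)$ be the set of fractional coordinates. The {\it drift} of $x$ is the maximum of $|x_v-p|$ over $v\in F(x)$. We call $x$ a {\it partial solution} if its drift is at most $\eps/2$ and every vertex of value $1$ has only neighbors of value $0$.
\end{definition}

The girth enters only through the following standard fact, which is proved in Appendix~\ref{app:partition}.

\begin{prop}\label{prop:partition}
For $0<\xi\le\frac12$ there are constants $0<\delta(\xi)\le1$ and $B(\xi)$ with the following property. Every set $H$ of at most $n^{\delta(\xi)}$ vertices has a random partition into sets that induce trees on at most $B(\xi)$ vertices, such that each edge of $G[H]$ joins two different parts with probability at most $\xi$. In particular, $G[H]$ has at most $(1+2\xi)|H|$ edges.
\end{prop}

\paragraph{Rounding on the graph.} The next lemma prepares a set $U$ for rounding without changing the mean. The vertices of its set $J$ can afterwards be set to $0$ or $1$ independently.

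\begin{lemma}\label{lem:round}
There is a constant $K$ such that the following holds. Let $U\subseteq F\subseteq[n]$ and $0<\zeta\le\frac12$, and let $x\in\R^F$ satisfy $|x_v-p|\le\eps/2$ on $F$. Put $R=\lceil\eta^{-1}\log(d/\zeta)\rceil$. Let $H$ be the set of vertices at distance at most $R+1$ from $U$ in $G[F]$, and assume $|H|\le n^{\delta(\eta)}$. Then there are disjoint random sets $J\subseteq H$ and $F'\subseteq F\setminus U$, and a random vector $X$ supported on $J\cup F'$, such that:
\begin{enumerate}
\item $\E X=x$. Moreover, $\frac12\le X_v\le1-\frac\eps2$ on $J$, $|X_v-x_v|\le\zeta$ on $F'$, and $X_v=x_v$ on $F\setminus H$.
\item All neighbors in $G[F]$ of a vertex of $J$ lie in $H\setminus(J\cup F')$.
\item $\Pr[v\in J\cup F']\ge\eta/3$ for $v\in F$, and $\Pr[v\in F']\ge\eta/3$ for $v\in F\setminus U$.
\item $F$ can be split into $K$ classes so that, within each class, the triples $(X_v,1_{v\in J},1_{v\in F'})$ are mutually independent.
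\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:partition} to $H$ with $\xi=\eta$. Call $A$ a {\it piece} if it is a part with probability $q_A>0$, so that $\sum_{A\ni v}q_A=1$ for $v\in H$. Give each piece, independently, an exponential clock of rate $q_A$, a uniformly chosen side of its bipartition, and a uniform label in $[0,1]$. Let $A(v)$ be the piece containing $v$ whose clock rings first.

For an edge $uv$ of $G[H]$, the pieces containing exactly one end have total rate at most $2\eta$. Hence $\Pr[A(u)\ne A(v)]\le2\eta$. Let $S$ be the set of $v\in H$ that lie on the chosen side of $A(v)$ and have $A(u)=A(v)$ for all neighbors $u\in H$. Then $S$ is stable, and $\pi_v:=\Pr[v\in S]$ lies in $[\frac12-d\eta,\frac12]$.

Put $\tau_v=(1-\eta)^i$ if $v$ is at distance $i\le R$ from $U$, and $\tau_v=0$ otherwise. Call $v$ {\it active} if $v\in H$ and the label of $A(v)$ is at most $\tau_v$. Let $J$ be the set of active vertices in $S$. Let $F'$ be the set of inactive vertices of $F$ with no neighbor in $J$. Part 2 is immediate. Every vertex of $S$ lies in $J$ or in $F'$, and the labels are independent of $S$. This gives part 3 for $v\in H$, while $F\setminus H\subseteq F'$ always holds.

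Let $\kappa_v$ be the probability that $v$ is inactive and has a neighbor in $J$. Then $\Pr[v\in J]=\tau_v\pi_v$ and $\Pr[v\notin F']=\tau_v+\kappa_v$. Suppose $v$ is at distance at most $R$ from $U$. A neighbor $u$ is active while $v$ is inactive with probability at most $2\eta\tau_u+\max\{0,\tau_u-\tau_v\}\le6\eta\tau_v$. So $\kappa_v\le6d\eta\tau_v$. Put $X_v=x_v$ if $v\in F'$, and
$$X_v=\frac{x_v(\tau_v+\kappa_v)}{\tau_v\pi_v}\quad\mbox{if }v\in J.$$
The last value lies between $2x_v\ge\frac12$ and $(1-\eps)(1+6d\eta)/(1-2d\eta)\le1-\frac\eps2$. For any other $v$ we have $\tau_v=0$ and $\kappa_v\le d(1-\eta)^R\le\zeta$, and we put $X_v=x_v/(1-\kappa_v)$ if $v\in F'$. This gives part 1.

The triple of $v$ depends only on the pieces that come within distance $2$ of $v$. So a greedy coloring in which vertices of equal color are at distance more than $B(\eta)+3$ gives part 4.
\end{proof}

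Let $R_0$ be the value of $R$ for $\zeta=\eps/8$, and put
$$\ell=2R_0+2,\qquad\delta=\min\{\delta(\eta),\delta(\tfrac1{4\ell})\},\qquad Q=Q_\delta(G).$$
Every partial solution $x$ lies in $Q$. Indeed, for a set $U_1$ of at most $n^\delta$ vertices, apply Lemma~\ref{lem:round} with $U=F=U_1\cap F(x)$. It writes $x|_F$ as the mean of vectors in $[0,1]^F$ with stable support, and no vertex of value $1$ has a neighbor in $F$. The next lemma is a local converse.

\begin{lemma}\label{lem:decomp}
There is a constant $C_1$ such that the following holds. Let $x$ be a partial solution of drift at most $\eps/8$, and let $F=F(x)$. Let $y\in Q$ agree with $x$ outside $F$, and let $\|y-x\|\le\rho$, where $\rho\ge1$ and $C_1\rho^2\le n^\delta$. Then there is a set $Z\subseteq F$ with $|Z|\le C_1\rho^2$ such that $y$ is a convex combination of partial solutions $\hat x$ of drift at most $3\eps/8$, each of which agrees with $y$ outside $Z$ and has $F\setminus Z\subseteq F(\hat x)$.
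\end{lemma}

\begin{proof}
We work in $G[F]$. Let $T_0=\{v:|y_v-x_v|>\eps/8\}$, and let $T_1$ consist of $T_0$ and its neighbors. Then $|T_1|=O(\rho^2)$. Starting from $T=T_1$, repeat the following step. If a path with between $2$ and $\ell$ edges joins two vertices of $T$ and has its interior outside $T$, add the interior to $T$.

After $t$ steps, $|T|\le|T_1|+t\ell$, and $T$ spans at least $|T|-|T_1|+t$ edges. As long as $|T|\le n^\delta$, it spans at most $(1+\frac1{2\ell})|T|$ edges, which forces $t\le\frac52|T_1|$. So for large $C_1$ the process stops with $|T|=O(\rho^2)$.

Let $u\in T$ have a neighbor outside $T$. Then $u\notin T_0$, so $y$ is within $\eps/4$ of $p$ on $F_u=(F\setminus T)\cup\{u\}$. Apply Lemma~\ref{lem:round} to $y|_{F_u}$ with $U=\{u\}$ and $\zeta=\eps/8$, and call its set $H_u$. Round the coordinates in $J$ to $0$ or $1$, preserving their means. This gives a random vector $X^u$ with mean $y|_{F_u}$ and $X^u_u\in\{0,1\}$. By the choice of $T$, the sets $H_u$ are pairwise disjoint, and no vertex of $H_u\setminus\{u\}$ has a neighbor in $T\setminus\{u\}$.

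Since $y\in Q$, we can choose $\hat x|_T$ to be the incidence vector of a random stable set of $G[T]$ with mean $y|_T$. On each $H_u$, choose $\hat x$ according to the law of $X^u$ conditioned on $X^u_u=\hat x_u$. Outside $Z=T\cup\bigcup_uH_u$, put $\hat x=y$. Both $X^u_u$ and $\hat x_u$ are Bernoulli variables of mean $y_u$, so $\E\hat x=y$. By parts 1 and 2 of Lemma~\ref{lem:round}, $\hat x$ is a partial solution of drift at most $3\eps/8$. Finally, $|Z|\le d^{R_0+2}|T|=O(\rho^2)$.
\end{proof}

\paragraph{Lattice subspaces.} The adversary will impose linear equations and must keep them solvable in integers. Fix an integer $C_0\ge8+8\sqrt{C_1}$, and put $c_1=\sqrt{\eta/(48K)}$ and
$$m=\lfloor n^{c_0}\rfloor,\qquad q=m^{2C_0+6},\qquad L=m^2q,\qquad w=L^4,\qquad W=w/c_1.$$
No exponent in a bound of the form $m^{O(1)}$ below depends on $c_0$. We choose the constant $c_0>0$ so small that all these bounds, including $w^2$, are at most $n^{\delta/4}$.

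\begin{definition}
Let $V\subseteq\R^F$ be a rational subspace. Write $\det V\ge1$ for the covolume of the lattice $V\cap\Z^F$, with $\det\{0\}=1$, and put
$$\Psi(V)=\log\det V-\dim V\cdot\log(2W).$$
We call $V$ {\it small} if $\dim V\le L/\log L$ and $\log\det V\le L$. We call $V$ {\it $r$-regular on $F$} if:
\begin{itemize}
\item[(R1)] $\|\theta\|_\infty\le\|\theta\|/r^2$ for all $\theta\in V$;
\item[(R2)] whenever $\theta\in V$ and $z\in\Z^F$ satisfy $\|\theta-z\|_\infty\le\frac12$ and $\|\theta-z\|<r$, we have $z\in V$.
\end{itemize}
\end{definition}

\begin{prop}\label{prop:det}
Let $V\subseteq\R^F$ be rational, let $F'\subseteq F$, and let $N=\{\theta\in V:\theta|_{F'}=0\}$.
\begin{enumerate}
\item $\det(V|_{F'})\le\det V/\det N$. Also, $\det(V+\R z)\le\det V\cdot\dist(z,V)$ for $z\in\Z^F\setminus V$.
\item If $V$ is small and satisfies (R1) with $r=w$, then $\Psi(V)\ge\dim V\cdot\log2$ and $\Psi(V|_{F'})\le\Psi(V)-\dim N\cdot\log2$.
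\item If in addition $\Psi(V)\le2mq\log n$, then $V$ remains small after adding up to $q$ integer vectors, each at distance at most $n^2$ from $V$.
\end{enumerate}
\end{prop}

\begin{proof}
\begin{enumerate}
\item The projection of $V\cap\Z^F$ onto $V\cap N^\perp$ has covolume $\det V/\det N$. Restriction to $F'$ is a contraction, and it maps this lattice onto a full-rank sublattice of $V|_{F'}\cap\Z^F$. For the second claim, consider the lattice generated by $V\cap\Z^F$ and $z$.
\item By (R1), nonzero integer vectors of $V$ have norm at least $w^2$. By Minkowski's first theorem, a rational subspace of $V$ of dimension $j\ge1$ has determinant at least $(w^2/\sqrt j)^j\ge(4W)^j$. Apply this to $V$ and to $N$, and use part 1.
\item By part 2, $\dim V=O(mq\log n)$, and hence $\log\det V=O(mq\log^2n)$. By part 1, the new vectors increase these numbers by at most $q$ and $2q\log n$.\qedhere
\end{enumerate}
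\end{proof}

Regularity can be restored by deleting few coordinates.

\begin{lemma}\label{lem:regularize}
Let $V$ be small and $w$-regular on $F$, with $\Psi(V)\le2(m-1)q\log n$. Let $U_0\subseteq F$, and let $b_1,\dots,b_q\in\Z^F$ have norm at most $n^2$. Then there are a set $U$ with $U_0\subseteq U\subseteq F$ and $|U\setminus U_0|\le m^{O(1)}$, and a small subspace $\hat V$ that is $W$-regular on $F\setminus U$, such that $\hat V$ contains the restrictions of $V$ and of all $b_j$ to $F\setminus U$, and
$$\Psi(\hat V)\le\Psi(V)+2q\log n.$$
\end{lemma}

\begin{proof}
To {\it clean} a small subspace, repeatedly delete a coordinate $v$ for which some $\theta$ in the current subspace has $|\theta_v|>\|\theta\|/W^2$. A deletion either lowers the dimension without raising the determinant, or multiplies the determinant by at most $(1-W^{-4})^{1/2}$. Determinants are at least $1$. So cleaning stops after at most $L+2LW^4$ deletions, with a small subspace that satisfies (R1) for $r=W$.

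Add the $b_j$ to $V$, delete $U_0$, and clean. The result $V_1$, on a set $F_1$, is spanned by $V|_{F_1}$ and the $b_j|_{F_1}$. Proposition~\ref{prop:det} gives $\Psi(V_1)\le\Psi(V)+2q\log n$.

Suppose $\theta$ and $z$ violate (R2) for $V_1$ with $r=W$. Clean the small subspace $V_1+\R z$, and obtain $V_2=V_1|_{F_2}+\R z|_{F_2}$ on a set $F_2$. We claim that $\Psi(V_2)\le\Psi(V_1)-\log2$.

If $z|_{F_2}\notin V_1|_{F_2}$, then adding this vector raises the dimension and multiplies the determinant by at most $W$, and the claim follows. So assume $V_2=V_1|_{F_2}$. By Proposition~\ref{prop:det}, part 2, we may also assume that restriction is injective on $V_1$. Let $\theta'\in V_1$ be the vector with $\theta'|_{F_2}=z|_{F_2}$.

If $\theta'$ is not integral, then the lattice of $V_1$ restricts to a proper sublattice of the lattice of $V_2$. So $\det V_2\le\frac12\det V_1$. If $\theta'$ is integral, then $z-\theta'$ is a nonzero integer vector. Hence $\|\theta-\theta'\|_\infty\ge\frac12$, and $\|\theta-\theta'\|\ge W^2/2$ by (R1). But $\|(\theta-\theta')|_{F_2}\|=\|(\theta-z)|_{F_2}\|<W$. So restriction is a contraction of $V_1$ with a singular value at most $2/W$, and again $\det V_2\le\frac12\det V_1$. This proves the claim.

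Replace $V_1$ by $V_2$ and repeat. Since $\Psi\ge0$ after each cleaning, there are at most $L$ repetitions.
\end{proof}

Regularity also survives the deletion of a random set of coordinates. Write $D_F(\theta)$ for the distance from $\theta|_F$ to $\Z^F$. We will use the following volume bound. If $V$ is small, of dimension $j$, and has no nonzero integer vector of norm at most $1$, then a ball of radius $\frac12$ embeds in the torus $V/(V\cap\Z^F)$. This ball contains a cube of side $j^{-1/2}$, so it has relative volume at least
\begin{equation}\label{eq:volume}
j^{-j/2}/\det V\ge e^{-2L}.
\end{equation}

\begin{lemma}\label{lem:thin}
Let $r\in\{w,W\}$, and let $V$ be small and $r$-regular on $F$. Let $F'\subseteq F$ be random, with membership mutually independent within each of $K$ classes that partition $F$. Suppose that all but at most $r^2$ elements of $F$ lie in $F'$ with probability at least $\eta/3$. Then, with probability $1-o(1)$:
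\begin{enumerate}
\item $\|\theta|_{F'}\|\ge c_1\|\theta\|$ for all $\theta\in V$;
\item $V|_{F'}$ is small and $c_1r$-regular on $F'$;
\item every integer vector of $V|_{F'}$ is the restriction of an integer vector of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that with probability $1-o(1)$, every $\theta\in V$ satisfies
\begin{equation}\label{eq:thin}
D_F(\theta)\ge r\quad\Longrightarrow\quad D_{F'}(\theta)\ge c_1r.
\end{equation}
Both functions are $1$-Lipschitz on the torus. By \eqref{eq:volume}, the torus has a $1$-net of at most $e^{2L}$ points. Let $\theta_0$ be a net point with $D_F(\theta_0)\ge r-1$. Each coordinate contributes at most $\frac14$ to $D_F(\theta_0)^2$. So the non-exceptional coordinates of some class contribute at least $r^2/(2K)$. By Chernoff's bound, $D_{F'}(\theta_0)^2\ge\eta r^2/(12K)=(2c_1r)^2$ with probability $1-e^{-\Omega(r^2)}$. A union bound over the net gives \eqref{eq:thin}.

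If $\theta\in V$ and $\|\theta\|=r$, then $\|\theta\|_\infty\le\frac12$ by (R1), and so $D_F(\theta)=r$. Thus \eqref{eq:thin} gives part 1, and with it (R1) for $V|_{F'}$.

Next let $\theta\in V$ and $z'\in\Z^{F'}$ satisfy $\|\theta|_{F'}-z'\|_\infty\le\frac12$ and $\|\theta|_{F'}-z'\|<c_1r$. Extend $z'$ to an integer vector $z\in\Z^F$ nearest to $\theta$. By \eqref{eq:thin}, $\|\theta-z\|<r$, so $z\in V$. This gives (R2) for $V|_{F'}$, and also part 3. Smallness follows from Proposition~\ref{prop:det}.
\end{proof}

The purpose of regularity is the following local limit theorem.

\begin{lemma}\label{lem:llt}
Let $V$ be small and $c_1w$-regular on $F$. Let $\bar x\in[\frac\eps4,1-\frac\eps4]^F$ satisfy $\langle z,\bar x\rangle\in\Z$ for all $z\in V\cap\Z^F$. If $Y\in\{0,1\}^F$ has independent coordinates and mean $\bar x$, then $\Pr[Y-\bar x\perp V]\ge e^{-3L}$.
\end{lemma}

\begin{proof}
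For each value of $Y$, the map $\theta\mapsto e^{2\pi i\langle\theta,Y-\bar x\rangle}$ is a character of the torus $V/(V\cap\Z^F)$. It is trivial exactly when $Y-\bar x\perp V$. So the probability in question is the average over the torus of $f(\theta)=\E e^{2\pi i\langle\theta,Y-\bar x\rangle}$. We have
$$|f(\theta)|^2=\prod_{v\in F}\big(1-4\bar x_v(1-\bar x_v)\sin^2(\pi\theta_v)\big)\le e^{-\Omega(D_F(\theta)^2)}.$$
Hence the points with $D_F(\theta)\ge L$ contribute at most $e^{-\Omega(L^2)}$ in absolute value. By (R2), every other point has a representative $\theta\in V$ with $\|\theta\|<L$. For it, (R1) gives $\sum_v|\theta_v|^3\le L^3/(c_1w)^2=o(1)$. Taylor expansion of each factor then yields
$$f(\theta)=(1+o(1))\exp\Big(-2\pi^2\sum_v\bar x_v(1-\bar x_v)\theta_v^2\Big).$$
So $f$ has positive real part at these points, and real part $\Omega(1)$ when $\|\theta\|\le\frac12$. By \eqref{eq:volume}, the average is at least $\Omega(e^{-2L})-e^{-\Omega(L^2)}\ge e^{-3L}$.
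\end{proof}

\paragraph{The adversary.} A {\it wall} is an affine function $h$ on $\R^n$ with $\|\nabla h\|\le1$.

\begin{definition}
A {\it state} of {\it time} $t\in\{0,\dots,m\}$ and {\it scale} $\sigma\in[L^3,mL^3]$ is a triple $\Sigma=(x,V,\W)$ with the following properties, where $F=F(x)$.
\begin{itemize}
\item[(S1)] $x$ is a partial solution with drift at most $t\eps/(8m)$ and at most $tn^{\delta/4}$ integral coordinates.
\item[(S2)] $V$ is small and $w$-regular on $F$, and $\Psi(V)\le2tq\log n$. The affine space $A=x+T$, where $T=\R^F\cap V^\perp$, contains an integer point.
\item[(S3)] $\W$ is a set of at most $tm^{\log n}$ walls, and $\sum_{h\in\W}m^{h(y)/\sigma}\le t/m$ for all $y\in A$ with $\|y-x\|\le C_0\sigma$.
\end{itemize}
A state $\Sigma'$ {\it refines} $\Sigma$ if $A'\subseteq A$ and $\W'\supseteq\W$. The state $\Sigma$ {\it forces} an inequality if the point $x'$ of every state that refines $\Sigma$ satisfies it.
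\end{definition}

By (S3), every wall is nonpositive on the ball of radius $C_0\sigma$ around $x$ in $A$. The next lemma turns a point that respects the walls back into a state.

\begin{lemma}\label{lem:repair}
Let $\Sigma=(x,V,\W)$ be a state of time $t<m$ and scale $\sigma$. Let $\hat x$ be a partial solution that agrees with $x$ outside $F$, with
$$|F\setminus F(\hat x)|\le w^2,\qquad\|\hat x-x\|\le w,\qquad\dist(\hat x,A)\le1.$$
Let $\sigma'\in[L^3,\sigma]$. Let $\W'\supseteq\W$ be a set of at most $(t+1)m^{\log n}$ walls whose weights $\omega_h=m^{h(\hat x)/\sigma'}$ sum to at most $(t+\frac12)/m$. Then $\Sigma$ is refined by a state $(x',V',\W')$ of time $t+1$ and scale $\sigma'$, such that all points of $A'$ agree with $\hat x$ outside $F(\hat x)$.
\end{lemma}

\begin{proof}
{\it Step 1: new equations.} The positive semidefinite matrix $M=\sum_{h\in\W'}\omega_h\nabla h\nabla h^{\top}$ has trace at most $1$. Let $u_1,\dots,u_q$ be orthonormal eigenvectors for its $q$ largest eigenvalues. Let $b_j$ be the restriction to $F$ of an integer vector nearest to $nu_j$. If $\Delta\in\R^F$ is orthogonal to all $b_j$, then $|\langle u_j,\Delta\rangle|\le\|\Delta\|/\sqrt n$. The other eigenvalues are at most $1/q$, so
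\begin{equation}\label{eq:quad}
\Delta^{\top}M\Delta\le(1/n+1/q)\|\Delta\|^2\le2\|\Delta\|^2/q.
\end{equation}
Let $U_0$ consist of $F\setminus F(\hat x)$ and all $v$ with $|\hat x_v-x_v|>m^{-2}$. Then $|U_0|\le w^2+w^2m^4$. Lemma~\ref{lem:regularize} gives a set $U$ of size $m^{O(1)}$ and a subspace $\hat V$.

{\it Step 2: rounding on the graph.} Apply Lemma~\ref{lem:round} to $\hat x$ on $F(\hat x)$, with the set $U\cap F(\hat x)$ and $\zeta=m^{-2}$. Here $R=O(\log m)$, so $|H|\le m^{O(1)}$. Extend $X$ by $\hat x$ outside $F(\hat x)$, and put $F^*=J\cup F'$.

Hoeffding's inequality, applied in each of the $K$ classes, gives $\Pr[|\langle u,X-\hat x\rangle|>L]\le e^{-\Omega(L^2)}$ whenever $\|u\|\le1$. There are at most $e^L$ walls. So we can fix an outcome with the following three properties.
\begin{itemize}
\item $|\langle u,X-\hat x\rangle|\le L$ for the gradient $u$ of each wall in $\W'$, and for each $u$ in an orthonormal basis of $V$.
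\item The conclusions of Lemma~\ref{lem:thin} hold for $V$ and $F^*\subseteq F$, with $r=w$.
\item They also hold for $\hat V$ and $F'\subseteq F\setminus U$, with $r=W$.
\end{itemize}
Put $V'=\hat V|_{F'}$. It is small and $w$-regular on $F'$, and $\Psi(V')\le\Psi(\hat V)\le2(t+1)q\log n$.

We have $\|\Pi_V(X-x)\|=\dist(X,A)\le1+L^{3/2}$. By Lemma~\ref{lem:thin}, part 1, the map $\theta|_{F^*}\mapsto\langle\theta,x-X\rangle$ is a well-defined linear functional on $V|_{F^*}$ of norm $O(L^{3/2})$. Let $\Delta_1\in V|_{F^*}$ represent it. Then $\bar x:=X+\Delta_1$ lies in $A$. We have $\|\Delta_1\|=O(L^{3/2})$, and $\|\Delta_1\|_\infty\le m^{-2}$ by (R1). So $\bar x$ takes values in $[\frac\eps4,1-\frac\eps4]$ on $F^*$ and is integral elsewhere.

{\it Step 3: solving the equations.} Let $Y\in\{0,1\}^n$ have independent coordinates and mean $\bar x$. Since $A$ contains an integer point, $\langle z,\bar x\rangle\in\Z$ for all $z\in V\cap\Z^F$. By Lemma~\ref{lem:thin}, part 3, the same holds for all integer vectors of $V|_{F^*}$. So Lemma~\ref{lem:llt} gives $\Pr[Y\in A]\ge e^{-3L}$.

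On the other hand, $\Pr[|\langle u,Y-\bar x\rangle|>L]\le2e^{-2L^2}$ whenever $\|u\|\le1$. Hence we can fix $Y\in A$ such that $|\langle u,Y-\bar x\rangle|\le L$ for $u=(\nabla h)|_J$, $h\in\W'$, and for each $u$ in an orthonormal basis of $V'$. Put $\Delta_2=\Pi_{V'}(Y-\bar x)$, so that $\|\Delta_2\|\le L^{3/2}$ and $\|\Delta_2\|_\infty\le m^{-2}$. Define $x'=\bar x+\Delta_2$ on $F'$, and $x'=Y$ elsewhere.

{\it Step 4: verification.} On $F'$ we have $|x'_v-x_v|\le4m^{-2}\le\eps/(8m)$. By Lemma~\ref{lem:round}, part 2, $x'$ is a partial solution with $F(x')=F'$. At most $w^2+|H|\le n^{\delta/4}$ coordinates have become integral. This gives (S1).

By construction, $x'-Y$ lies in $T'=\R^{F'}\cap V'^\perp$. So $A'=Y+T'$, which completes (S2). Since $V'\supseteq V|_{F'}$, we have $T'\subseteq T$ and $A'\subseteq A$. All points of $A'$ agree with $\hat x$ outside $F(\hat x)$.

For (S3), write
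$$x'-\hat x=(X-\hat x)+\Delta_1+(Y-\bar x)|_J+\Delta_2.$$
This shows $|h(x')-h(\hat x)|\le L^2\le\sigma'/L$ for all $h\in\W'$. Let $\Delta\in T'$ with $\|\Delta\|\le C_0\sigma'$, and put $s_h=\langle\nabla h,\Delta\rangle/\sigma'\in[-C_0,C_0]$. The vector $\Delta$ is orthogonal to all $b_j$. So \eqref{eq:quad} and the Cauchy-Schwarz inequality give $\sum_h\omega_h|s_h|\le C_0\sqrt{2/q}$. Since $m^{s_h}\le1+|s_h|m^{C_0}\log m$, we conclude that
$$\sum_{h\in\W'}m^{h(x'+\Delta)/\sigma'}\le m^{1/L}\left(\frac{t+\frac12}{m}+C_0\sqrt{2/q}\;m^{C_0}\log m\right)\le\frac{t+1}m.\qedhere$$
\end{proof}

We now come to the two moves of the adversary.

\begin{lemma}\label{lem:moves}
Let $\Sigma$ be a state of time $t<m$ and scale $\sigma\ge L^3\log n$. Let $(a_i,b_i)\in\Z^n\times\Z$ be at most $m^{\log n}$ pairs. Then $\Sigma$ is refined by a state of time $t+1$ that either
\begin{enumerate}
\item has scale $\sigma$ and forces $\langle a_i,\cdot\rangle\ge b_i+1$ for some $i$, or
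\item has scale $\sigma/\log n$ and forces $\langle a_i,\cdot\rangle\le b_i$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho=8\sigma$, and consider one pair $(a,b)$. Let $y$ maximize $\langle a,\cdot\rangle$ over the points of $Q\cap A$ at distance at most $\rho$ from $x$. Put $u=(y-x)/\rho$. The center $x$ lies in the polytope $Q\cap A$, so the Lagrange multiplier rule applies. It gives $\lambda\in\R^n$ and $\mu\ge0$ such that $y$ maximizes $\langle\lambda,\cdot\rangle$ over $Q$, the vector $a-\lambda-\mu u$ is orthogonal to $T$, and $\mu=0$ unless $\|u\|=1$.

Define the wall $h(z)=\langle u,z-x\rangle-4\sigma$ and the number $\beta=\langle a,y\rangle-\mu h(y)$. Then
\begin{equation}\label{eq:kkt}
\langle a,z\rangle=\beta+\langle\lambda,z-y\rangle+\mu h(z)\qquad\mbox{for all }z\in A.
\end{equation}

Suppose first that $\beta\le b$ for every pair. Add all their walls $h$ to $\W$, and put $\sigma'=\sigma/\log n$. Each new wall has $h(x)=-4\sigma$, so the new walls have total weight at most $m^{-3\log n}$ at $x$. The old walls are nonpositive at $x$, so their weights do not increase. Apply Lemma~\ref{lem:repair} with $\hat x=x$. The point of any refining state lies in $Q\cap A$ and satisfies $h\le0$. By \eqref{eq:kkt}, it satisfies $\langle a,\cdot\rangle\le\beta\le b$. This is alternative 2.

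Now suppose that $\beta>b$ for some pair. Decompose $y$ by Lemma~\ref{lem:decomp}, and choose a point $\hat x$ of the decomposition with $h(\hat x)\ge h(y)$. All points of the decomposition lie in $Q$, so they all maximize $\langle\lambda,\cdot\rangle$ over $Q$. Small changes of $\hat x$ on $F(\hat x)$ keep it a partial solution. Hence $\lambda$ vanishes on $F(\hat x)$.

The points $\hat x$ and $y$ differ in at most $C_1\rho^2\le w^2$ coordinates. Therefore $\|\hat x-x\|\le(1+\sqrt{C_1})\rho\le C_0\sigma$. By (R1), $\dist(\hat x,A)=\|\Pi_V(\hat x-y)\|\le\|\hat x-y\|_1/w^2\le1$. Applying (S3) at the projection of $\hat x$ onto $A$, we see that the old walls have total weight at most $m^{1/\sigma}t/m\le t/m+m^{-2}$ at $\hat x$.

If $\mu>0$, add the wall $-h$. In this case $h(\hat x)\ge h(y)=4\sigma$, so its weight is at most $m^{-4}$. Lemma~\ref{lem:repair}, with $\sigma'=\sigma$, gives a state $\Sigma'$. On $A'$, the middle term of \eqref{eq:kkt} vanishes, so $\langle a,\cdot\rangle=\beta+\mu h$ there.

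Let $\Sigma''$ refine $\Sigma'$. By (S3), we have $\langle a,\cdot\rangle\ge\beta>b$ on the ball of radius $2$ around $x''$ in $A''$. Let $g=\Pi_{T''}a$. If $g=0$, then $\langle a,\cdot\rangle$ is constant on $A''$. This space contains an integer point, so $\langle a,x''\rangle\ge b+1$. If $g\ne0$, then $\|g\|\ge\frac12$; otherwise (R2) would put $a|_{F''}$ in $V''$. Evaluating at $x''-2g/\|g\|$ now gives $\langle a,x''\rangle\ge\beta+2\|g\|>b+1$. This is alternative 1.
\end{proof}

A {\it branching tree} is a rooted binary tree in which the two edges below each internal node carry inequalities $\langle a,x\rangle\le b$ and $\langle a,x\rangle\ge b+1$, with $a,b$ integral. The {\it cell} of a leaf is the set defined by the inequalities on its path from the root.

\begin{theorem}\label{thm:trees}
There is a constant $c_2>0$ such that, in every branching tree with at most $n^{c_2\log n/\log\log n}$ leaves, some cell contains a partial solution with at most $n^{\delta/2}$ integral coordinates.
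\end{theorem}

\begin{proof}
Put $f(j,s)=2^{-s}\binom{j+s}s$, so that $f(j,s)=f(j-1,s)+\frac12f(j,s-1)$ for $j,s\ge1$.

\medskip\noindent{\bf Claim:} Let $j\ge0$ and $0\le s\le\log n$ be integers. Let $\Sigma$ have time at most $m-j-s$ and scale at least $L^3(\log n)^s$. If a branching tree has $N\le\max\{1,f(j,s)\}$ leaves, then some state that refines $\Sigma$ forces all the inequalities of some cell.
\medskip

We use induction on $j+s$. The case $N=1$ is trivial, so assume $2\le N\le f(j,s)$. Then $j,s\ge1$. We may also assume $N>f(j,s-1)$.

Walk down from the root $\nu_0$, always to a child with the larger number of leaves. Stop at the first node $\nu_r$ with at most $\max\{1,f(j,s-1)\}$ leaves. Each of $\nu_1,\dots,\nu_r$ has more than $\frac12f(j,s-1)$ leaves. Write the inequality on the edge $\nu_{i-1}\nu_i$ as $\langle a_i,x\rangle\le b_i$, changing signs if necessary. Since $r\le N\le m^s\le m^{\log n}$, Lemma~\ref{lem:moves} applies to these pairs.

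In alternative 2, the new state forces the whole path to $\nu_r$. Apply the induction hypothesis for $(j,s-1)$ to this state and the subtree at $\nu_r$.

In alternative 1, the new state forces the inequality that leads to the sibling of some $\nu_i$. Replace the subtree at $\nu_{i-1}$ by the subtree at this sibling. The resulting tree has fewer than $f(j,s)-\frac12f(j,s-1)=f(j-1,s)$ leaves. Apply the induction hypothesis for $(j-1,s)$ to it. Each of its cells differs from an original cell at most by the inequality that is already forced. This proves the claim.

The triple $((p,\dots,p),\{0\},\emptyset)$ is a state of time $0$ and scale $mL^3$. Apply the claim with $s=\lfloor\log m/\log\log n\rfloor$ and $j=m-s$. Then
$$f(j,s)\ge\Big(\frac m{2s}\Big)^s=n^{\Omega(\log n/\log\log n)}.$$
The point of the resulting state has at most $mn^{\delta/4}\le n^{\delta/2}$ integral coordinates.
\end{proof}

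The results of Section 1 now follow.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c=c_2/2$. Proposition~\ref{prop:simulate} in Appendix~\ref{app:simulate} turns the given tree into a branching tree. This multiplies the size by at most $n^{O(\log\log n)}$, so Theorem~\ref{thm:trees} applies. The partial solution that it gives lies in $Q$, hence in the root polytope, and hence in the polytope of a leaf of the given tree.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gaps}]
Choose $d>4/\eps^2$ such that $d-1$ is a prime congruent to $1$ modulo $4$. Lubotzky, Phillips and Sarnak~\cite{LPS} construct infinitely many $d$-regular graphs with girth at least $\frac23\log_{d-1}n$ and least adjacency eigenvalue $-\lambda\ge-2\sqrt{d-1}$. By Hoffman's bound, their stable sets have at most $n\lambda/(d+\lambda)\le\eps n$ vertices. The Rayleigh quotient of a $\pm1$ vector shows that their cuts have at most $(\frac12+\frac\lambda{2d})|E|\le(\frac12+\eps)|E|$ edges. Part 1 now follows from Theorem~\ref{thm:main}, applied with $\eps/10$.

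For part 2, turn the tree into a branching tree by Proposition~\ref{prop:simulate}, and substitute $z_{uv}=x_u+x_v$. This gives a branching tree in $\R^n$. Theorem~\ref{thm:trees}, applied with $\eps/10$, gives a partial solution $x$ such that $(x,z)$ lies in a cell. It satisfies $\sum_ez_e=d\sum_vx_v>(1-\eps)|E|$. It remains to check that $(x,z)\in M_\delta(G)$.

On stable sets, $x_u+x_v=|x_u-x_v|$. So $x\in Q$ gives the first defining property of $M_\delta(G)$, and with it the inequalities for cycles of length at most $n^\delta$. A longer cycle has at least $n^\delta-2n^{\delta/2}$ edges with two fractional ends. Each of them contributes at least $\eps/10$ to the left side of a cycle inequality, and all other terms are nonnegative.
\end{proof}

\section{Example that shows the hard instances are typical}\label{sec:random}

\begin{example}
Fix $d\ge3$ and $0<\eps\le\frac1{10}$. Let $G$ be a uniformly random $d$-regular graph on $n$ vertices, and take its edge relaxation as the root polytope. For large $d$, its stable sets have $O(n\log d/d)$ vertices with high probability~\cite{Bol}.
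\end{example}

\noindent{\bf Claim:} For some $c>0$, with high probability, no branch-and-cut tree with at most $n^{c\log n/\log\log n}$ nodes and cuts of dimension at most $\log n$ proves $\sum_vx_v\le(\frac12-2\eps)n$.

\begin{proof}
For $j\le\log n$, the expected number of cycles of length $j$ is $O((d-1)^j)$, by the configuration model. Put $\gamma=1/(4\log d)$. By Markov's inequality, with high probability at most $\sqrt n$ vertices lie on cycles shorter than $\gamma\log n$. Turn the tree into a branching tree, set the variables of these vertices to $0$, and apply Theorem~\ref{thm:trees} to the remaining graph. Extended by zeros, the resulting point lies in the edge relaxation of $G$ and in a cell. Its value is at least $(\frac12-\frac32\eps)n-o(n)$.
\end{proof}

\section{Future directions}\label{sec:future}

The second move in Lemma~\ref{lem:moves} divides the scale by $\log n$, and the scale starts at a fixed power of $n$. This is what limits the bound to quasi-polynomial size. For extended formulations, the quasi-polynomial bound of~\cite{CLRS} was later improved to $2^{n^{\Omega(1)}}$ in~\cite{KMR}. We expect the same here, but have not been able to prove it.

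\begin{conjecture}
Theorem~\ref{thm:main} holds with $2^{n^c}$ in place of $n^{c\log n/\log\log n}$.
\end{conjecture}

Our reduction for maximum cut uses the fact that $z_{uv}$ is a linear function of $x$ on stable sets when $uv$ is an edge. It does not cover formulations with an integer variable for every pair of vertices. Allowing such variables would be a first step towards a general statement.

\begin{conjecture}
For every maximum constraint satisfaction problem over a finite domain, branch-and-cut trees of polynomial size that start from a fixed level of the Sherali-Adams hierarchy, with all lifted variables declared integer, have the same worst-case approximation ratio as the basic linear relaxation.
\end{conjecture}

\appendix

\section{Random partitions in graphs of large girth}\label{app:partition}

The argument combines the ideas of~\cite{LS} and~\cite{Baker}.

\begin{proof}[Proof of Proposition~\ref{prop:partition}]
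Put $\xi'=\xi/3$, $g=\gamma\log n$ and $\delta(\xi)=\min\{1,\xi'\gamma/4\}$. While some vertex $u\in H$ is unassigned, draw an integer $r\ge0$ with $\Pr[r\ge i]=(1-\xi')^i$. Form a new part from the ball of radius $r$ around $u$ in the graph induced by the unassigned vertices of $H$. The law of $r$ is memoryless. So the first ball that contains an end of a given edge misses the other end with probability at most $\xi'$.

Some radius is at least $g/2-1$ with probability at most $|H|(1-\xi')^{g/2-1}\le\xi'$. In that event, use the partition into singletons. Otherwise every part induces a tree, by the girth assumption.

Root these trees and put $D=\lceil1/\xi'\rceil$. Delete the edges between depths $i$ and $i+1$ for all $i$ in a uniformly random residue class modulo $D$. The components have at most $B(\xi)=d^D$ vertices, and each edge is cut with total probability at most $3\xi'=\xi$. Since fewer than $|H|$ edges remain uncut, $G[H]$ has at most $|H|/(1-\xi)\le(1+2\xi)|H|$ edges.
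\end{proof}

\section{Replacing cuts by branching}\label{app:simulate}

The following is Lenstra's recursion~\cite{Len}. It uses the flatness theorem in the form proved in~\cite{KL}: a nonempty compact convex subset of $\R^k$ without integer points has width $O(k^2)$ in some primitive integer direction.

\begin{prop}\label{prop:simulate}
Consider a branch-and-cut tree with $N$ nodes, root polytope $P$, and cuts of dimension at most $k$. There is a branching tree with at most $N\cdot2^{O(k\log(2k))}$ leaves such that, for each cell $C$, the set $P\cap C$ is either empty or the polytope of a leaf of the given tree.
\end{prop}

\begin{proof}
Let $P'$ be a polytope with no point satisfying $Bx\in\Z^k$. We show that there is a branching tree with $\phi(k)=2^{O(k\log(2k))}$ leaves whose cells all miss $P'$. If $P'$ is empty, which must be the case when $k=0$, one leaf suffices.

Otherwise, apply the flatness theorem to $BP'$. After multiplying $B$ by a unimodular matrix, its first row $a$ takes $O(k^2)$ integer values on $P'$. A chain of branchings on $a$ separates the corresponding hyperplanes and creates two further cells, which miss $P'$. On each hyperplane, recurse with the other $k-1$ rows. Thus $\phi(k)\le O(k^2)\,\phi(k-1)+2$.

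Now scale each cut of the given tree to the form $\langle a,x\rangle\le b$ with $a,b$ integral, and replace it by the branching on $(a,b)$. The first child has the same polytope as before. The second child has no point with $Bx\in\Z^k$, so we attach to it the tree constructed above.
\end{proof}

\end{document}
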